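# The optimal Liouville theorem and universal blow-up rates for the fractional Fujita equation, with or without memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\alpha<2$, $p>1$ and $p(n-\alpha)<n+\alpha$. We prove that $u_t+(-\Delta)^{\alpha/2}u=u^p$ has no nontrivial nonnegative solution on $\mathbb R^n\times\mathbb R$, and that blow-up of nonnegative solutions of the Cauchy problem is always of type I. More generally, we prove universal bounds for $(\partial_t+(-\Delta)^{\alpha/2})^su=u^p$ with arbitrary nonnegative history, for all $\alpha,s\in(0,2]$ and all Sobolev-subcritical $p$. The history is controlled through Willems' solution formula for $(\partial_t+A)^s$. No monotonicity formula or extension problem is used.

## 1. Introduction

Let $n\ge1$, $0<\alpha\le2$, $0<s\le2$ and $A=(-\Delta)^{\alpha/2}$. We study nonnegative solutions of
$$(\partial_t+A)^su=u^p. \tag{1.1}$$
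Throughout, we assume
$$p>1,\qquad p(n-\alpha s)<n+\alpha s, \tag{1.2}$$
and we put $\beta=s/(p-1)$. In this range there are no positive steady states. The problem is whether there are also no positive solutions defined for all times, and whether every solution blowing up at time $T$ is $O((T-t)^{-\beta})$, that is, of type I.

### Previous results

* **The Laplacian, $\alpha=2$, with $s\le 1$.** Quittner [Q] solved the problem for $s=1$. For $s<1$, Ferreira and de Pablo [FP] treated the Fujita range. Guo, Ouyang and Xie [GOX] recently obtained the full range (1.2) for $n\geq 2$, together with local universal estimates. They use the local parabolic extension of $(\partial_t-\Delta)^s$.
* **The fractional Fujita equation, $\alpha<2$ and $s=1$.** To our knowledge, the Liouville theorem was known only for $p\le1+\alpha/n$, where it follows from Sugitani's blow-up theorem [S]; see also [CW]. For $\alpha=1$, Deng, Sire, Wei and Wu [DSWW] proved Giga–Kohn-type classification results in a non-optimal range of $p$. The obstacles to that approach are discussed in [SWWY]. In the recent paper [MT], the type I upper bound remains conditional.
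* **Order $s>1$.** We know of no such Liouville theorem beyond the Fujita range. For $\alpha=s=2$, equation (1.1) is the parabolic Lane–Emden system $u_t-\Delta u=v$, $v_t-\Delta v=u^p$. Its Fujita range is $p(n-2)\le n+2$ [EH].

### Solutions with history

Let $S(t)=e^{-tA}$, with convolution kernel $K_t$, and put
$$G(x,t)=\Gamma(s)^{-1}t^{s-1}K_t(x)\mathbf 1_{t>0}.$$
Write $s=\ell+\sigma$ with $\ell\in\{0,1\}$ and $0<\sigma\le1$. Willems [W] found the following formula for the mild solution of $(\partial_t+A)^sH=0$ on $t>T_0$ with history $g$ on $t\le T_0$:
$$H(t)=\frac{\sin\pi\sigma}{\pi}\int_{-\infty}^{T_0}\Big(\frac{t-T_0}{T_0-t'}\Big)^{\sigma}\frac{S(t-t')g(t')}{t-t'}\,dt'+\ell\,\frac{(t-T_0)^{s-1}}{\Gamma(s)}S(t-T_0)g_1. \tag{1.3}$$
If $\sigma=1$, the first term is replaced by $S(t-T_0)g(T_0)$. The datum $g_1$ occurs only for $s>1$ and represents $(\partial_t+A)^{s-1}g(T_0)$.

We allow $g$ and $g_1$ to be arbitrary nonnegative Borel functions. A **mild solution** of (1.1) on $(T_0,T)$, where $T\le\infty$, is a continuous function $u:\mathbb R^n\times(T_0,T)\to[0,\infty)$ satisfying pointwise
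$$u(t)=H(t)+\frac1{\Gamma(s)}\int_{T_0}^t(t-t')^{s-1}S(t-t')u^p(t')\,dt'. \tag{1.4}$$
For $s=1$ this is Duhamel's formula. We also allow $T_0=-\infty$, with $H=0$. An **entire solution** is a mild solution on $\mathbb R$, so that $u=G*u^p$.

### Results

**Theorem 1.** *Assume (1.2). There is $C=C(n,\alpha,s,p)$ such that every mild solution on $(T_0,T)$ satisfies*
$$u(x,t)\le C\big[(t-T_0)^{-\beta}+(T-t)^{-\beta}\big],$$
*where $\infty^{-\beta}=0$. In particular, every entire solution vanishes.*

The constant does not depend on the history. For two equations without memory we also prove a local version.

**Theorem 2.** *Let $I$ be an open interval, $\Omega\subset\mathbb R^n\times I$ an open set, and $u\ge0$ continuous in $\Omega$. Assume one of the following, with the equation holding in $\Omega$ in the sense of distributions.*

* *(a) $0<\alpha<2$, $s=1$, (1.2) holds, and $u_t+(-\Delta)^{\alpha/2}u=u^p$. Here $u\ge0$ on $\mathbb R^n\times I$, and $(1+|x|)^{-n-\alpha}u\in L^1(\mathbb R^n\times J)$ for every compact $J\subset I$.*
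* *(b) $\alpha=s=2$, (1.2) holds, and $(\partial_t-\Delta)^2u=u^p$.*

*Then $u(x,t)\le C(n,\alpha,s,p)R^{-\beta}$ whenever $B_{R^{1/\alpha}}(x)\times(t-R,t+R)\subset\Omega$. In particular, $u\equiv0$ if $\Omega=\mathbb R^{n+1}$.*

For the fractional Fujita equation, take $T_0=0$ in Theorem 1. A nonnegative mild solution that blows up at $T<\infty$ satisfies
$$\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}\qquad(T/2\le t<T),$$
and a global one satisfies $\|u(t)\|_\infty\le Ct^{-1/(p-1)}$. Theorem 2(b) gives the Liouville theorem for the Lane–Emden system above whenever $p(n-4)<n+4$, with no sign condition on $v$.

The results are sharp in two respects. If $n>\alpha s$ and $p=\frac{n+\alpha s}{n-\alpha s}$, a multiple of $(1+|x|^2)^{-(n-\alpha s)/2}$ is an entire solution [L]. Also, a multiple of $(T-t)^{-\beta}$ is always a mild solution on $(-\infty,T)$.

**The new cases are $\alpha<2$ with any $s\in(0,2]$, and $\alpha=2$ with $1<s\le2$.** We claim no novelty for $\alpha=2$, $s\le1$, and we do not treat $s>2$.

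### Method and credit

The key idea of [W] is that the semigroup law reduces identities for $(\partial_t+A)^s$ to scalar fractional calculus. As a result, the history acts through an explicit positive scalar kernel times $S(t-t')$. In Section 3, the scalar reduction gives a universal integral bound, and the explicit kernel gives a Harnack inequality for the history. Together they show that everything beyond distance $R$ contributes only $O(R^{-\beta})$.

To exclude bounded entire solutions, we bound superlevel sets by the time dissipation, using the elliptic Liouville theorem and a covering. This scheme appears in [GOX] and simplifies that of [Q]. Both papers rely on local parabolic energy identities, which are not available here. Their replacement is Proposition 8, the main new estimate. The doubling argument is from [PQS].

## 2. Notation and quoted facts

Unless stated otherwise, constants $C,c>0$ depend only on $n,\alpha,s,p$. Put
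$$d=n/\alpha,\qquad \omega(x)=(1+|x|)^{-n-\alpha},\qquad \mu=2\beta+s-d.$$
Then $\beta p=\beta+s$ and $\beta(p+1)=\mu+d$. Condition (1.2) says that $\mu>0$.

For $z=(x,t)$, let
$$\rho(z)=\max(|x|^\alpha,|t|),\qquad Q_r(z_0)=\{z:\rho(z-z_0)<r\},\qquad Q_r=Q_r(0).$$
The function $\sqrt\rho$ is subadditive, and $|Q_r|=cr^{d+1}$. Put $G_R=G\mathbf 1_{Q_R}\in L^1$. All our solution classes are invariant under the **rescaling**
$$u\mapsto r^\beta u(x_0+r^{1/\alpha}x,\ t_0+rt).$$

The kernel $K_t(x)=t^{-d}K_1(t^{-1/\alpha}x)$ is a smooth positive probability density. It satisfies
$$K_t(x)+|x||\nabla K_t(x)|+t|\partial_tK_t(x)|\le Ct\,(t+|x|^\alpha)^{-d-1}, \tag{2.1}$$
$$K_t(x)\le CK_{t+\theta}(x+y)\qquad(t\ge1,\ 1\le\theta\le2,\ |y|\le1). \tag{2.2}$$
For $\alpha<2$, these follow from scaling, the estimate $K_1\asymp\omega$ of [BG], and the identity $\nabla K_1(x)=-2\pi xK_1^{(n+2)}(|x|)$, where $K^{(n+2)}$ is the kernel in dimension $n+2$. For $\alpha=2$ they are elementary; for (2.2), use $|x+y|^2/(t+\theta)\le|x|^2/t+|y|^2/\theta$.

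We also use the elliptic Liouville theorem [L, Theorem 1.4].

**(E)** *If $0<\gamma<n$ and $1<p<\frac{n+\gamma}{n-\gamma}$, then $V=|x|^{\gamma-n}*V^p$ has no positive bounded continuous solution on $\mathbb R^n$.*

The integral $\int_0^\infty G(x,t)\,dt$ equals $c|x|^{\alpha s-n}$ if $\alpha s<n$ and is infinite otherwise. Hence, under (1.2), **every bounded time-independent entire solution is zero**.

## 3. Removing the history

**Lemma 3.** *If $u$ is a mild solution and $[t-r,t+3r]\subset(T_0,T)$, then for every $x$,*
$$\iint_{Q_r(x,t)}u^p\le Cr^{d+1-\beta p}.$$

*Proof.* Rescale so that $(x,t)=0$ and $r=1$. Put
$$y(t)=[S(3-t)u^p(t)](0),\qquad Y(t)=\frac1{\Gamma(s)}\int_{-1}^t(t-t')^{s-1}y(t')\,dt'.$$
By (1.4), $Y(3)\le u(0,3)<\infty$. Thus $X=\int_{-1}^2(2-t)^{\beta p}y\,dt$ is finite.

Apply $S(3-t)$ to (1.4). Positivity, the semigroup law and Jensen's inequality give
$$Y(t)\le[S(3-t)u(t)](0)\le y(t)^{1/p}\qquad(-1<t<3).$$
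By the beta integral and Hölder's inequality,
$$\frac{\Gamma(\beta+1)}{\Gamma(\beta+s+1)}X=\int_{-1}^2(2-t)^\beta Y\,dt\le\int_{-1}^2\big((2-t)^{\beta p}y\big)^{1/p}dt\le CX^{1/p}.$$
So $X\le C$. The claim follows because $K_{3-t}(x)\ge c$ on $Q_1$. ∎

Call a continuous function $u\ge0$ on an open set $\Omega$ an **$M$-approximate solution** if
$$|u(z)-G_R*u^p(z)|\le MR^{-\beta}\qquad\text{whenever }Q_{16R}(z)\subset\Omega. \tag{3.1}$$
Rescaling preserves this property, with the same $M$.

**Lemma 4.** *Every mild solution is a $C$-approximate solution in $\mathbb R^n\times(T_0,T)$.*

*Proof.* Rescale so that $z=0$ and $R=1$. Then $(-16,16)\subset(T_0,T)$. For $0\le t\le2$, let
$$h(t)=H(t)+\frac1{\Gamma(s)}\int_{T_0}^{-1}(t-t')^{s-1}S(t-t')u^p(t')\,dt'.$$
Then $0\le h\le u$. By (1.3), $h$ is a superposition, with nonnegative weights independent of $t$, of functions
$$(t-T_0)^{e_1}(t-t')^{e_2}S(t-t')q,\qquad q\ge0,\quad t'\le-1,\quad |e_1|,|e_2|\le1.$$
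The first factor is absent if $T_0=-\infty$.

As $t$ runs over $[0,2]$, each scalar factor changes by a factor of at most $3$. Hence (2.2) gives
$$h(0,0)\le Ch(y,\theta)\le Cu(y,\theta)\qquad(|y|\le1,\ 1\le\theta\le2).$$
Average over $(y,\theta)$ and apply Lemma 3 on $Q_1(0,1)$. This gives $h(0,0)\le C$.

The remaining part of $u(0)-G_1*u^p(0)$ is
$$\int_{-1}^0\int_{|y|\ge1}G(y,-t')u^p(y,t')\,dy\,dt'\le C\int_{-1}^0\int_{\mathbb R^n}\omega\,u^p\le C.$$
Here we used (2.1) and then summed Lemma 3 over a lattice of unit cylinders. ∎

## 4. Compactness and peaks

**Lemma 5.** *Let $u_k$ be $M$-approximate solutions in $Q_k$, with $u_k\le B$ there. Then a subsequence converges locally uniformly to a bounded entire solution.*

*Proof.* Fix $R$ and a compact set. For large $k$ and $z,z'$ in that set,
$$|u_k(z)-u_k(z')|\le B^p\|G_R(\cdot+z-z')-G_R\|_1+2MR^{-\beta}.$$
Since $R$ is arbitrary and each $u_k$ is continuous, the sequence is locally equicontinuous. Any subsequential limit $U$ satisfies $|U-G_R*U^p|\le MR^{-\beta}$ for all $R$. Monotone convergence gives $U=G*U^p$. ∎

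Call $z$ an **$(L,r)$-peak** of $u$ if $Q_{Lr}(z)$ lies in the domain of $u$ and
$$u(z)>r^{-\beta},\qquad u\le(r/2)^{-\beta}\ \text{ on }Q_{Lr}(z).$$

**Lemma 6.** *If $u$ is continuous on $Q_{16Lr}(z_0)$ and $u(z_0)>r^{-\beta}$, then this cylinder contains an $(L,2^{-j}r)$-peak for some $j\ge0$.*

*Proof.* Put $r_j=2^{-j}r$. If $u(z_j)>r_j^{-\beta}$ and $z_j$ is not an $(L,r_j)$-peak, choose $z_{j+1}\in Q_{Lr_j}(z_j)$ with $u(z_{j+1})>r_{j+1}^{-\beta}$. Since $\sum_j\sqrt{Lr_j}<\sqrt{12Lr}$, all these cylinders lie in $Q_{12Lr}(z_0)$, where $u$ is bounded. So the process stops. ∎

Fix $\psi\in C_c^\infty(Q_1)$ with $\widehat\psi>0$ everywhere. For example, take a Gaussian times $\psi_0*\psi_0$, where $\psi_0\ne0$ is smooth, real and even, with small support. Define
$$\Psi=\partial_t\psi\quad\text{if }s\le1,\qquad\Psi=\partial_t\Delta\psi\quad\text{if }s>1.$$
Write $\psi_r(x,t)=r^{-d-1}\psi(r^{-1/\alpha}x,t/r)$, and define $\Psi_r$ in the same way.

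**Lemma 7.** *There is $L=L(n,\alpha,s,p)\ge1$ such that every $(L,r)$-peak $z$ of an entire solution $u$ satisfies*
$$\iint_{Q_{Lr}(z)}|\Psi_r*u|^2\ge L^{-2}r^{d+1-2\beta}.$$

*Proof.* Suppose this fails for every $L=k\in\mathbb N$. After rescaling, there are entire solutions $u_k$ with a $(k,1)$-peak at $0$ and $\iint_{Q_k}|\Psi*u_k|^2<k^{-2}$. Lemmas 4 and 5 give a bounded entire solution $U$ with $U(0)\ge1$ and $\Psi*U=0$.

Since $\widehat\psi$ is smooth and has no zeros, $\partial_tU=0$ if $s\le1$, and $\partial_t\Delta U=0$ if $s>1$.

In the second case, $U(\cdot,t)-U(\cdot,0)$ is bounded and harmonic, hence constant. Thus $U(x,t)=V(x)+b(t)$, where $b(t)=\inf_xU(x,t)\ge0$ is continuous. If $b\not\equiv0$, then, because $s>1$,
$$U(x,t)\ge\frac1{\Gamma(s)}\int_{-\infty}^t(t-t')^{s-1}b(t')^p\,dt'$$
is bounded below by a positive constant for all $x$ and all large $t$. This contradicts Lemma 3 as $r\to\infty$. So $b\equiv0$.

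In both cases $U$ is nonzero and independent of time, contrary to Section 2. ∎

## 5. The dissipation estimate

**Proposition 8.** *Let $u$ be a bounded entire solution, and put*
$$F=\sup_z\iint_{Q_1(z)}u^{p+1}<\infty.$$
*There is $w\in L^2(\mathbb R^{n+1})$ such that*
$$|u-w|\le C\ \text{ on }Q_9,\qquad\|\Psi_r*w\|_2^2\le C(1+F)\,r^{s+1}\quad(0<r\le1).$$
*The constants do not depend on $\|u\|_\infty$.*

*Proof.* Put $f=u^p$ and $P(x,t)=t^{s-1}(t+|x|^\alpha)^{-d-1}\mathbf 1_{t>0}$. By (2.1), $G\le CtP$ and $|\partial_tG|\le CP$.

**Step 1: the distant past.** Cover the slab of time lags $[2^j,2^{j+1}]$ by a lattice of translates of $Q_{2^j}$, indexed by $k\in\mathbb Z^n$. On the part of the slab in the $k$-th cylinder, $P\le C2^{j(s-d-2)}\omega(k)$. Lemma 3 gives
$$(P\mathbf 1_{t\ge1})*f\le C\sum_{j\ge0}2^{j(s-d-2)}2^{j(d+1-\beta p)}=C\sum_{j\ge0}2^{-j(1+\beta)}\le C. \tag{5.1}$$

**Step 2: $u$ is Lipschitz in time.** This step is only qualitative, and its constants may depend on $u$.

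Let $\eta(t)$ be a smooth cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Put $u_1=(\eta G)*f$. Since $|\partial_t((1-\eta)G)|\le CP\mathbf 1_{t\ge1}$, (5.1) shows that $u-u_1$ is Lipschitz in time.

Let $D_\theta$ denote the time difference with step $\theta\in(0,1]$, and fix an irrational $\varepsilon\in(0,\min(s,1))$. The bounds $\|G(\cdot,t)\|_1\le Ct^{s-1}$ and $\|\partial_tG(\cdot,t)\|_1\le Ct^{s-2}$ give $\|D_\theta(\eta G)\|_1=O(\theta^\varepsilon)$.

Suppose $\|D_\theta u\|_\infty=O(\theta^{k\varepsilon})$ with $k\varepsilon<1$, as is true for $k=0$. The same bound then holds for $f$, so
$$D_\theta^2u_1=D_\theta(\eta G)*D_\theta f=O(\theta^{(k+1)\varepsilon}).$$
Iterating the identity $D_\theta=\frac12D_{2\theta}-\frac12D_\theta^2$ gives $\|D_\theta u_1\|_\infty=O(\theta^{\min((k+1)\varepsilon,1)})$, and the same follows for $u$. After finitely many steps we obtain $\partial_tu,\partial_tf\in L^\infty$.

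**Step 3: localization.** Fix cutoffs with values in $[0,1]$: $\varphi\in C_c^\infty(Q_{16})$ equal to $1$ on $Q_9$, and $\chi\in C_c^\infty(Q_{36})$ equal to $1$ on $Q_{25}$. Put
$$v=G*(\chi f),\qquad h=u-v=G*((1-\chi)f),\qquad w=\varphi v.$$
At points of $Q_{16}$, only lags outside $Q_1$ contribute to $h$. By Lemma 4, $0\le h\le u-G_1*f\le C$ there. This proves the first assertion.

For $0<t<1$ we have $\int_{B_1}K_t\ge c$, and hence $\omega\le C\,\omega*K_t$. So for $0<t<1$ and $|x|\ge1$,
$$P(x,t)\le Ct^{s-1}\omega(x)\le C(\omega*_xG)(x,t),$$
where $*_x$ denotes convolution in space. For $x\ne0$, the function $G(x,\cdot)$ is locally absolutely continuous on $\mathbb R$, including at $t=0$. Fubini's theorem, (5.1) and the equation $G*f=u$ therefore give
$$|\partial_th|\le C(P\mathbf 1_{Q_1^c})*f\le C(1+\omega*_xu)\quad\text{a.e. on }Q_{16}. \tag{5.2}$$
By Minkowski's inequality, $\|\omega*_xu\|_{L^{p+1}(Q_{16})}\le CF^{1/(p+1)}$.

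Since $f\,\partial_tu=\partial_t(u^{p+1})/(p+1)$, we have
$$\iint\varphi f\,\partial_tw=\iint\varphi\varphi_tfv-\frac2{p+1}\iint\varphi\varphi_tu^{p+1}-\iint\varphi^2f\,\partial_th.$$
Using $0\le v\le u$, (5.2) and Hölder's inequality, we obtain
$$\Big|\iint\varphi f\,\partial_tw\Big|\le C(1+F). \tag{5.3}$$

**Step 4: a negative Sobolev norm.** Let $\zeta=(\xi,\tau)$ be the Fourier variable. We normalize $d\zeta$ so that Plancherel's identity has no constant. Put
$$a=1+|\xi|^\alpha,\qquad\lambda=a+i\tau,\qquad\Lambda=|\lambda|,\qquad m=\lambda^s.$$
Let $\tilde f=e^{-t}\chi f$ and $\tilde v=e^{-t}v=(e^{-t}G)*\tilde f$. The integrable kernel $e^{-t}G$ has Fourier transform $1/m$, so $m\widehat{\tilde v}=\widehat{\tilde f}$. We claim that
$$\|\Lambda^{s/2}\widehat{\tilde v}\|_2^2=\|\Lambda^{-s/2}\widehat{\tilde f}\|_2^2\le CF. \tag{5.4}$$

We use the maximal function method of Hedberg [H] and Adams [A]. For each $\zeta$ there is a dyadic $r\le1$ with $1\le r\Lambda<2$, and for this $r$ we have $\widehat{\psi_r}(\zeta)\ge c$. Thus $\Lambda^{-s}\le C\sum_rr^s|\widehat{\psi_r}|^2$, the sum running over dyadic $r\le1$.

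Let $\mathcal M$ be the maximal operator over the cylinders $Q_r(z)$. By Lemma 3,
$$|\psi_r*\tilde f|\le C\min(r^{-\beta p},\mathcal M\tilde f).$$
Since $0<s<2\beta p$, for every $X\ge0$ we have
$$\sum_rr^s\min(r^{-2\beta p},X^2)\le CX^{2-s/(\beta p)}=CX^{(p+1)/p}.$$
Plancherel's identity and the maximal theorem now give
$$\|\Lambda^{-s/2}\widehat{\tilde f}\|_2^2\le C\iint(\mathcal M\tilde f)^{(p+1)/p}\le C\iint\tilde f^{(p+1)/p}\le CF,$$
which is (5.4).

**Step 5: a commutator.** Put $\phi=e^t\varphi$, so that $w=\phi\tilde v$ and $\phi\tilde f=\varphi f$. Then
$$m\widehat w=\widehat{\varphi f}+\mathcal R,\qquad\mathcal R(\zeta)=\int\big(m(\zeta)-m(\zeta')\big)\,\widehat\phi(\zeta-\zeta')\,\widehat{\tilde v}(\zeta')\,d\zeta'. \tag{5.5}$$
Let primes denote values at $\zeta'$, and put $\kappa=1+|\zeta-\zeta'|$. We have
$$|\lambda-\lambda'|\le C\kappa^2(a')^{1/2}.$$
For $\alpha\le1$ this follows from $|a-a'|\le|\xi-\xi'|^\alpha$. For $\alpha>1$ it follows from the mean value theorem and $\alpha-1\le\alpha/2$. As $1\le a\le\Lambda$, this estimate and its symmetric version show that $a/a'$, $\Lambda/\Lambda'$ and their reciprocals are at most $C\kappa^2$.

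In the right half-plane we also have
$$|m-m'|\le C|\lambda-\lambda'|\max(\Lambda,\Lambda')^{s-1}.$$
To see this, integrate the derivative along the segment if $|\lambda-\lambda'|\le\frac12\max(\Lambda,\Lambda')$, and use the triangle inequality otherwise.

Consequently, for a fixed $N$,
$$a^{-1/2}\Lambda^{1-s/2}|m-m'|\le C\kappa^N(\Lambda')^{s/2}.$$
Since $\widehat\phi$ is a Schwartz function, Young's inequality and (5.4) give
$$\|a^{-1/2}\Lambda^{1-s/2}\mathcal R\|_2^2\le CF. \tag{5.6}$$
In the same way, $\Lambda\le C\kappa^2\Lambda'$ and $\tilde f\in L^2$ imply $m\widehat w\in L^2$. By Step 2, $\tau\widehat w\in L^2$.

**Step 6: positivity.** Let $\vartheta=|\arg\lambda|\in[0,\pi/2)$. Then $\tau\operatorname{Im}m=|\tau|\Lambda^s\sin(s\vartheta)$. Concavity of the sine on $[0,\pi]$ gives $\sin(s\vartheta)\ge\frac s2\sin2\vartheta$ for $s\le2$, and $\sin(s\vartheta)\ge s\sin\vartheta$ for $s\le1$. Therefore
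$$\tau\operatorname{Im}m\ge s\,\tau^2a\Lambda^{s-2}\quad(s\le2),\qquad\tau\operatorname{Im}m\ge s\,\tau^2\Lambda^{s-1}\quad(s\le1). \tag{5.7}$$
Define the dissipation
$$\mathcal E=\int\tau\operatorname{Im}m\,|\widehat w|^2\,d\zeta=\operatorname{Re}\int m\widehat w\;\overline{i\tau\widehat w}\,d\zeta<\infty.$$
Insert (5.5), and use (5.3), (5.6) and (5.7):
$$\mathcal E\le C(1+F)+CF^{1/2}\|\tau a^{1/2}\Lambda^{s/2-1}\widehat w\|_2\le C(1+F)+CF^{1/2}\mathcal E^{1/2}.$$
Hence $\mathcal E\le C(1+F)$.

Finally, let $0<r\le1$ and $Y=1+r|\xi|^\alpha+r|\tau|$. Then $Y\ge r\Lambda$, and $\widehat{\psi_r}$ decays faster than any power of $Y$, uniformly in $r$. If $s\le1$,
$$|\widehat{\Psi_r}|^2=r^2\tau^2|\widehat{\psi_r}|^2\le Cr^2\tau^2Y^{s-1}\le Cr^{s+1}\tau^2\Lambda^{s-1}.$$
If $1<s\le2$,
$$|\widehat{\Psi_r}|^2=r^2\tau^2(r|\xi|^\alpha)^{4/\alpha}|\widehat{\psi_r}|^2\le Cr^3\tau^2aY^{s-2}\le Cr^{s+1}\tau^2a\Lambda^{s-2}.$$
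In both cases, (5.7) gives $\|\Psi_r*w\|_2^2\le Cr^{s+1}\mathcal E$. ∎

## 6. Proof of Theorem 1

**Proposition 9.** *Every bounded entire solution is zero.*

*Proof.* Take $L$ from Lemma 7 and $F,w$ from Proposition 8. Below, $r$ and $r'$ are dyadic numbers at most $r_0$, where $r_0\le1/(16L)$ is a small constant depending only on $n,\alpha,s,p$.

*Counting peaks.* If $z\in Q_4$ is an $(L,r)$-peak, then $Q_{Lr}(z)+Q_r\subset Q_9$. So $|\Psi_r*(u-w)|\le C$ on $Q_{Lr}(z)$. For small $r_0$, Lemma 7 gives
$$\|\Psi_r*w\|_{L^2(Q_{Lr}(z))}\ge L^{-1}r^{\frac{d+1}2-\beta}-C(Lr)^{\frac{d+1}2}\ge c\,r^{\frac{d+1}2-\beta}.$$
Let $Z_r$ be a maximal family of $(L,r)$-peaks in $Q_4$ whose cylinders $Q_{Lr}(z)$ are pairwise disjoint. Square, sum over $Z_r$ and apply Proposition 8:
$$\#Z_r\le C(1+F)\,r^{s+1-(d+1-2\beta)}=C(1+F)\,r^\mu. \tag{6.1}$$

*Superlevel sets.* Suppose $z_0\in Q_1$ and $u(z_0)>r^{-\beta}$. By Lemma 6, the cylinder $Q_{16Lr}(z_0)\subset Q_4$ contains an $(L,r')$-peak for some $r'\le r$. By maximality, that peak lies in $Q_{4Lr'}(z)$ for some $z\in Z_{r'}$. Hence
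$$Q_1\cap\{u>r^{-\beta}\}\subset\bigcup_{r'\le r}\ \bigcup_{z\in Z_{r'}}Q_{36Lr}(z). \tag{6.2}$$
Since $\mu>0$, we can sum (6.1) over $r'\le r$ to obtain
$$|Q_1\cap\{u>r^{-\beta}\}|\le C(1+F)\,r^{\mu+d+1}=C(1+F)\,r^{\beta(p+1)+1}.$$

*Absorption.* Decomposing into the sets where $(r')^{-\beta}<u\le(r'/2)^{-\beta}$, we find
$$\iint_{Q_1}u^{p+1}\le Cr^{-\beta(p+1)}+C(1+F)\sum_{r'\le r}r'.$$
This holds for every translate of $u$, with the same $F$. Therefore
$$F\le Cr^{-\beta(p+1)}+Cr(1+F).$$
As $F$ is finite, choosing $r$ to be a small enough constant gives $F\le C$.

*Conclusion.* By (6.1), there is now $r_1=r_1(n,\alpha,s,p)$ such that $Z_r$ is empty for all $r\le r_1$. By (6.2) and translation, $\|u\|_\infty\le r_1^{-\beta}$. This bound holds for every bounded entire solution, and so for every rescaling of $u$. Thus $R^\beta\|u\|_\infty\le r_1^{-\beta}$ for all $R>0$, and $u=0$. ∎

**Proposition 10.** *If $u$ is an $M$-approximate solution in $\Omega$ and $Q_R(z)\subset\Omega$, then $u(z)\le C(n,\alpha,s,p,M)R^{-\beta}$.*

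*Proof.* Otherwise there are $M$-approximate solutions $u_k$ on cylinders $Q_{16kr_k}(z_k)$ with $u_k(z_k)>r_k^{-\beta}$. Apply Lemma 6 with $L=k$ and rescale at the resulting peak. This yields $M$-approximate solutions $\tilde u_k$ in $Q_k$ with $\tilde u_k(0)>1$ and $\tilde u_k\le2^\beta$. Lemma 5 gives a nonzero bounded entire solution, contradicting Proposition 9. ∎

Theorem 1 follows from Lemma 4 and Proposition 10, on letting $R\uparrow\min(t-T_0,T-t)$. ∎

## 7. Proof of Theorem 2

By Proposition 10, it suffices to verify (3.1) with $M=C$. After rescaling, we must show that
$$Q_{16}\subset\Omega\quad\Longrightarrow\quad|u(0)-G_1*u^p(0)|\le C. \tag{7.1}$$
Fix new cutoffs with values in $[0,1]$: $\varphi\in C_c^\infty(Q_9)$ equal to $1$ on $Q_4$, and $\chi\in C_c^\infty(Q_2)$ equal to $1$ on $Q_1$. Fix an integer $N\ge4p/(p-1)$.

**Case (a).** Let $B(X,Y)=Y^N-X^N-NX^{N-1}(Y-X)$, which is nonnegative on $[0,1]^2$ by convexity. The singular integral formula for $A$ gives the standard identity
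$$A(\varphi^N)=N\varphi^{N-1}A\varphi-c_{n,\alpha}\int\frac{B(\varphi(x,t),\varphi(y,t))}{|x-y|^{n+\alpha}}\,dy.$$
If $|t|<4$ and $\varphi(x,t)\le\frac12$, the integral over $|y|<1$ is at least $c\,\omega(x)$. If $\varphi(x,t)>\frac12$, then $\omega(x)\le C\varphi(x,t)^{N-1}$. Thus
$$(-\partial_t+A)\varphi^N\le C\varphi^{N-1}-c\,\omega\,\mathbf 1_{|t|<4}.$$
Testing the equation with $\varphi^N$ gives
$$\iint u^p\varphi^N+c\int_{-4}^4\!\int u\,\omega\le C\iint u\varphi^{N-1}\le C\Big(\iint u^p\varphi^N\Big)^{1/p}.$$
Therefore
$$\iint_{Q_4}u^p+\int_{-4}^4\!\int u\,\omega\le C. \tag{7.2}$$

Next, $(\partial_t+A)(\chi G)=\delta_0+E$, where $E$ vanishes unless $0<t<2$, and
$$E(x,t)=\chi_tK_t(x)+c_{n,\alpha}\,\mathrm{p.v.}\!\int\frac{(\chi(x,t)-\chi(y,t))K_t(y)}{|x-y|^{n+\alpha}}\,dy.$$
We claim that $|E|\le C\omega$. There are three contributions.

* The first term is bounded and compactly supported, since $\chi_t=0$ on $Q_1$.
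* The integral over $|x-y|\ge\frac14$ is at most $C\omega(x)$ in absolute value, since $\int K_t=1$ and $\chi$ has compact support.
* The integral over $|x-y|<\frac14$ vanishes for large $|x|$, and also when $|x|\le\frac12$ and $t<1$. In the remaining cases, $K_t$ and $\nabla K_t$ are uniformly bounded on $B_{1/4}(x)$. The numerator is then a linear function of $y-x$ plus $O(|y-x|^2)$, so the principal value is bounded.

Test the equation with mollifications of $z\mapsto(\chi G)(-z)$. The mollified errors are bounded by $C\omega\mathbf 1_{|t|<4}$. Since $u$ is continuous in $\Omega$, passing to the limit and using (7.2) gives
$$|u(0)-(\chi G)*u^p(0)|\le C.$$
Finally, $\chi G-G_1$ is bounded and supported in $Q_2$. Another use of (7.2) proves (7.1).

**Case (b).** Here $|(-\partial_t-\Delta)^2\varphi^N|\le C\varphi^{N-4}$ and $(N-4)p\ge N$. Testing with $\varphi^N$ and applying Hölder's inequality gives $\iint_{Q_4}u^p\le C$.

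The kernel $G=tK_t\mathbf 1_{t>0}$ is a fundamental solution of $(\partial_t-\Delta)^2$ and is smooth away from the origin. Hence $(\partial_t-\Delta)^2(\chi G)=\delta_0+E$ with $E\in C_c^\infty(Q_2)$. The last paragraph of case (a) now applies and proves (7.1). ∎

## References

[A] D. R. Adams, *A note on Riesz potentials*, Duke Math. J. 42 (1975), 765–778.

[BG] R. M. Blumenthal, R. K. Getoor, *Some theorems on stable processes*, Trans. Amer. Math. Soc. 95 (1960), 263–273.

[CW] W. Chen, L. Wu, *Liouville theorems for fractional parabolic equations*, arXiv:2108.02075.

[DSWW] B. Deng, Y. Sire, J. Wei, K. Wu, *Classification of blow-ups and monotonicity formula for half Laplacian nonlinear heat equation*, arXiv:2002.01138.

[EH] M. Escobedo, M. A. Herrero, *Boundedness and blow up for a semilinear reaction-diffusion system*, J. Differential Equations 89 (1991), 176–202.

[FP] R. Ferreira, A. de Pablo, *Blow-up for a fully fractional heat equation*, arXiv:2212.10603.

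[GOX] Y. Guo, Y. Ouyang, J. Xie, *An optimal Liouville theorem for the fully fractional heat equation*, arXiv:2611.26767.

[H] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972), 505–510.

[L] Y. Y. Li, *Remark on some conformally invariant integral equations: the method of moving spheres*, J. Eur. Math. Soc. 6 (2004), 153–180.

[MT] M. Majdoub, B. T. Torebek, *Sharp lifespan estimates and Fujita phenomena for fractional Hardy–Hénon type parabolic equations*, arXiv:2606.26555.

[PQS] P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations*, Indiana Univ. Math. J. 56 (2007), 879–908.

[Q] P. Quittner, *Optimal Liouville theorems for superlinear parabolic problems*, Duke Math. J. 170 (2021), 1113–1136.

[S] S. Sugitani, *On nonexistence of global solutions for some nonlinear integral equations*, Osaka J. Math. 12 (1975), 45–51.

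[SWWY] Y. Sire, J. Wei, K. Wu, Z. Ye, *Giga–Kohn-type results for the fully fractional heat equation*, arXiv:2607.16785.

[W] J. Willems, *Dirichlet problems associated to abstract nonlocal space–time differential operators*, arXiv preprint, April 2024.
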